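# K-theory and periodic cyclic homology of Hecke algebras of Coxeter groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The Hecke algebra of a Coxeter group is a deformation of the group algebra, depending on labels $q_s$. For affine Weyl groups these algebras control representations of reductive $p$-adic groups. For other infinite Coxeter groups they arise from Kac–Moody groups and from the $L^2$-cohomology of buildings. We ask which invariants survive the deformation.

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Omega$ be a finitely generated virtually abelian group that acts on it. Put $G=W\rtimes\Omega$, and let $\mathcal H(G,q)$ be the Hecke algebra. For positive labels there are completions $\mathcal S(G,q)\subset C_r^*(G,q)$. Every affine Hecke algebra is of this form, and for those Solleveld's thesis [So1] proves
$$HP_*(\mathcal H(G,q))\cong HP_*(\mathcal S(G,q))\cong K_*(C_r^*(G,q))\otimes\mathbb C. \tag{1.1}$$
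It also conjectures that these groups, and the integral $K$-groups, do not depend on $q$. The following is known.

**1) The group case $q=1$.** Coxeter groups satisfy the Baum–Connes conjecture [BJS, HK], and the cyclic homology of group algebras was computed in [Bur].

**2) Affine groups.** Periodic cyclic homology is independent of $q$ for equal labels that are not roots of unity [BN] and for positive labels [So2]. The same holds for powers $q^\epsilon$ of positive labels with $\epsilon\notin i\mathbb R^\times$ [So3]. The integral $K$-theoretic statement, conjectured by Higson and Plymen, was proved in [So4]. These proofs use the representation theory of affine Hecke algebras.

**3) Right-angled groups.** Raum and Skalski [RS] proved that the $K$-theory is independent of $q$, by means of amalgamated free products. Rapid decay was proved in [CKL], and delocalized traces were studied in [NPRS].

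**4) Other Coxeter groups.** He and Schremmer [HS] determined the cocenter $HH_0$ of the generic Hecke algebra when $W$ is the Weyl group of a Kac–Moody group. We know of no general results on $K_*$ or $HP_*$.

In this paper we remove all conditions on $W$.

**Theorem 1.1.** *For every positive label function $q$ there is a canonical isomorphism*
$$K_*(C_r^*(G,q))\cong K_*(C_r^*(G)).$$
*It is given by continuation of $K$-theory classes along any path of positive labels from $q$ to $1$.*

**Theorem 1.2.** *Let $q$ be a complex label function such that the Hecke algebras of all finite standard parabolic subgroups of $W$ are semisimple. Then*
$$HP_*(\mathcal H(G,q))\cong HP_*(\mathbb C[G]).$$

Theorem 1.2 allows many roots of unity, so it enlarges the range in 2) for affine Hecke algebras as well. The two theorems extend the comparison of the outer terms of (1.1) to all Coxeter groups.

**Corollary 1.3.** *For positive $q$ and $i=0,1$,*
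$$HP_i(\mathcal H(G,q))\cong K_i(\mathcal S(G,q))\otimes\mathbb C\cong K_i(C_r^*(G,q))\otimes\mathbb C\cong\bigoplus_{\langle g\rangle}\bigoplus_{n\ge0}H_{i+2n}(Z_G(g);\mathbb C),$$
*where $\langle g\rangle$ runs over the conjugacy classes of elements of finite order.*

We do not treat $HP_*(\mathcal S(G,q))$. Nor do we compute $HP_*(\mathcal H(G,q))$ at the labels excluded in Theorem 1.2, where independence of $q$ can fail (Section 7).

Section 2 contains the definitions. In Section 3 we prove that all these Hecke algebras have the rapid decay property. This rests on the theorem of Chen and Hu [CH] that Lusztig's $a$-function is bounded.

In Section 4 we construct a bimodule resolution from the Davis complex. Its affine prototype is the Opdam–Reeder resolution in [So1, Section 3.2]. The idea of contracting it inside convex hulls comes from Opdam and Solleveld [OS].

Theorem 1.1 is proved in Section 5. There we adapt the Fredholm complexes of Kasparov and Skandalis [KS] and the exponential weights of Lafforgue [Laf]. Their arguments use tensor products of group representations, which are not available for Hecke algebras. We work with the bimodule resolution instead, and then let its two sides carry different labels.

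Theorem 1.2 is proved in Section 6. We use the classical fact that a coherent module with a connection is locally free; see [Ant] for its role in cyclic homology. To obtain coherent modules we filter the cyclic complex by a displacement function, like the one that He and Nie [HN] used for conjugacy classes. We end with some examples.

## 2. Definitions of Hecke algebras

We fix our notation and quote the result on structure constants that we need.

The group $\Omega$ acts on $W$ by automorphisms that preserve $S$. We extend the length function to $G$ by $\ell(w\omega)=\ell(w)$. We also use $\mathcal N(w\omega)=\ell(w)+|\omega|$, where $|\cdot|$ is a word length on $\Omega$.

A *label function* is a choice of numbers $q_s^{1/2}\in\mathbb C^\times$ for $s\in S$, constant on $G$-conjugacy classes. Put $\eta_s=q_s^{1/2}-q_s^{-1/2}$. The algebra $\mathcal H=\mathcal H(G,q)$ has a basis $\{N_g:g\in G\}$, with
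$$N_gN_h=N_{gh}\quad\text{if }\ell(gh)=\ell(g)+\ell(h),\qquad N_s^2=1+\eta_sN_s .$$
Let $\mathcal H_W$ be the span of the $N_w$ with $w\in W$. A subset $J\subset S$ is *spherical* if $W_J$ is finite, and then $\mathcal H_J$ denotes the span of the $N_w$ with $w\in W_J$.

Fix a reduced expression for each element of $W$. For $h=s_1\cdots s_m\omega$ and $I\subset\{1,\dots,m\}$, let $h_I$ be obtained by deleting the letters with index in $I$, and put $\eta_I=\prod_{i\in I}\eta_{s_i}$. By induction on $m$,
$$N_gN_h=\sum_kf_{g,h}^kN_k=\sum_I\eta_IN_{gh_I}, \tag{2.1}$$
where $I$ runs over a collection of subsets that depends on $g$ and $h$, but not on $q$.

**Theorem 2.1** [CH, Theorems 1.4 and 1.5]. *There is an $A\in\mathbb N$, depending only on $(W,S)$, such that $|I|\le A$ for every $I$ that occurs in (2.1).*

Suppose now that all $q_s^{1/2}$ are positive. Through the $\eta_s$ we identify the set $L$ of such label functions with a real vector space. The algebra $\mathcal H$ has the involution $N_g^*=N_{g^{-1}}$, and its completion for the orthonormal basis $\{N_g\}$ is $\ell^2(G)$, with norm $\|\cdot\|_2$. Left multiplication by $N_s$ is the operator
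$$\lambda(s)+\eta_s1_{\{g\,:\,\ell(sg)<\ell(g)\}}, \tag{2.2}$$
where $\lambda$ is the regular representation of $G$. So each $N_g$ is a bounded operator, depending norm-continuously on $q$.

We write $\|\cdot\|_o$ for the operator norm and $C_q=C_r^*(G,q)$ for the closure of $\mathcal H$. The vector $N_e$ defines a faithful trace on $C_q$. For a continuous map $\alpha:Z\to L$ from a compact metrizable space, let $C_\alpha\subset C(Z,B(\ell^2(G)))$ be the $C^*$-algebra generated by $C(Z)$ and the functions $z\mapsto N_g\in C_{\alpha(z)}$.

Let $\mathcal H^+$ be the Hecke algebra with $|\eta_s|$ in place of $\eta_s$, ordered coefficientwise. For $a=\sum a_gN_g\in\mathcal H$ put $|a|=\sum|a_g|N_g\in\mathcal H^+$. By (2.1), the structure constants of $\mathcal H^+$ are nonnegative and dominate those of $\mathcal H$. Hence
$$|ab|\le|a|\,|b|,\qquad\|a\|_o\le\big\||a|\big\|_o ,$$
and $\|\cdot\|_o$ is monotone on the nonnegative elements of $\mathcal H^+$.

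## 3. Estimating norms

In this section $q$ is positive. We deduce rapid decay for $\mathcal H$ from rapid decay for $G$, and use it to represent $K$-theory classes by exponentially decreasing elements. Let $\mathcal H_{\le n}$ be the span of the $N_g$ with $\mathcal N(g)\le n$.

**Theorem 3.1.** *There are $C,r>0$ such that $\|a\|_o\le C(1+n)^r\|a\|_2$ for all $n$ and all $a\in\mathcal H_{\le n}$.*

*Proof.* For $q=1$ this is property (RD) for $G$. It holds for $W$ by [Fen]. It follows for $G$ by [Jol], since $G$ contains some $W\times\mathbb Z^k$ with finite index.

Put $\mathrm{Sub}(h)=\{h_I:|I|\le A\}$, a set with at most $(1+\ell(h))^A$ elements. Since $N_g^*=N_{g^{-1}}$, we have $f_{g,h}^k=f_{g^{-1},k}^h$. Applying Theorem 2.1 to both sides, we find
$$f_{g,h}^k\ne0\quad\Longrightarrow\quad g^{-1}k\in\mathrm{Sub}(h)\ \text{ and }\ gh\in\mathrm{Sub}(k). \tag{3.1}$$
Moreover $|f_{g,h}^k|\le C_1(1+\ell(h))^A$, with $C_1=\max_s(1+|\eta_s|)^A$.

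Take $a,b\in\mathcal H_{\le n}$ and $c\in\mathcal H_{\le2n}$. Define two functions on $G\times G$:
$$\beta(u,h)=|b_h|\,1_{\mathrm{Sub}(h)}(u),\qquad\zeta(k,v)=|c_k|\,1_{\mathrm{Sub}(k)}(v).$$
With the substitution $u=g^{-1}k$, (3.1) gives
$$|\langle ab,c\rangle|\le C_1(1+n)^A\sum_{g,u,h}|a_g|\,\beta(u,h)\,\zeta(gu,gh).$$
The diagonal action of $G$ on $G\times G$ is free, so $\ell^2(G\times G)$ is a multiple of $\lambda$. Therefore the last sum is at most
$$\Big\|\sum_g|a_g|\lambda(g)\Big\|\,\|\beta\|_2\|\zeta\|_2\le\Big\|\sum_g|a_g|\lambda(g)\Big\|\,(1+2n)^A\|b\|_2\|c\|_2 .$$
As $ab\in\mathcal H_{\le2n}$, property (RD) for $G$ yields $C_2\ge1$ and $r$ such that
$$\|ab\|_2\le C_2(1+n)^r\|a\|_2\|b\|_2\qquad(a,b\in\mathcal H_{\le n}).$$

Assume that $a=a^*$, and apply this inequality to the successive squares $a^{2^j}\in\mathcal H_{\le2^jn}$. Since the trace is faithful,
$$\|a\|_o=\lim_{j\to\infty}\|a^{2^j}\|_2^{2^{-j}}\le\|a\|_2\prod_{j\ge0}\big(C_22^{jr}(1+n)^r\big)^{2^{-j-1}}=C_22^r(1+n)^r\|a\|_2 .$$
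A general $a$ is handled through its real and imaginary parts. $\square$

We define $\mathcal S(G,q)=\{a\in\ell^2(G):\mathcal N^na\in\ell^2(G)\text{ for all }n\}$.

**Corollary 3.2.** *The space $\mathcal S(G,q)$ is a dense subalgebra of $C_q$, closed under holomorphic functional calculus. In particular $K_*(\mathcal S(G,q))\cong K_*(C_q)$.*

*Proof.* We follow the argument of [So1, Section 5.2]. Theorem 3.1 for $\mathcal H^+$ and the Cauchy–Schwarz inequality give $\||a|\|_o\le C'\|(1+\mathcal N)^{r+1}a\|_2$.

Let $\delta$ be the closed derivation given by the commutator with multiplication by $\mathcal N$. By (3.1), $f_{g,h}^k\neq0$ implies $|\mathcal N(k)-\mathcal N(h)|\le\mathcal N(g)$. Hence $\|\delta^n(a)\|\le\||\mathcal N^na|\|_o$. Conversely $\delta^n(a)N_e=\mathcal N^na$. So $\mathcal S(G,q)=C_q\cap\bigcap_n\operatorname{dom}\delta^n$, and such a smooth domain is holomorphically closed. $\square$

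For $\epsilon\ge0$ let $\mathcal A_\epsilon$ be the completion of $\mathcal H$ for the submultiplicative norm
$$\|a\|_{[\epsilon]}=\Big\|\sum_ge^{\epsilon\ell(g)}|a_g|N_g\Big\|_o,$$
computed in $\mathcal H^+$. There are contractive homomorphisms $\mathcal A_\epsilon\to\mathcal A_0\to C_q$.

**Lemma 3.3.** *The group $K_0(C_q)$ is generated by the images of idempotent matrices over the algebras $\mathcal A_\epsilon$ with $\epsilon>0$.*

*Proof.* Let $p\in M_m(C_q)$ be a projection. Choose $a_0=a_0^*\in M_m(\mathcal H_{\le n})$ with $\|a_0-p\|_o<1/10$. Put $a_{j+1}=3a_j^2-2a_j^3$ and $y_j=a_j^2-a_j$.

We have $\|y_0\|_o\le1/8$ and $y_{j+1}=y_j^2(4y_j-3)$, so $\|y_j\|_o\le2^{-2^j}$. The entries of $y_j$ lie in $\mathcal H_{\le2\cdot3^jn}$. Theorem 3.1 for $\mathcal H^+$ now shows that $\|y_j\|_{[0]}\to0$.

Hence $\|y_j\|_{[\epsilon]}<1/4$ for some $j$ and some $\epsilon>0$. Then the spectrum of $a_j$ in $M_m(\mathcal A_\epsilon)$ misses the line $\operatorname{Re}z=1/2$. The spectral idempotent for $\operatorname{Re}z>1/2$ maps to the corresponding spectral projection of $a_0$, which is equivalent to $p$. $\square$

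## 4. A resolution from the Davis complex

We construct a resolution of $\mathcal H$ by bimodules. Chain contractions of the Davis complex can be transferred to it, provided that they stay inside certain convex hulls.

### 4.1. The resolution

We use the following facts from [Dav, Chapters 7 and 12]. Let $K$ be the geometric realization of the poset of spherical subsets of $S$. It is a strict fundamental domain for the action of $W$ on the Davis complex $\Sigma$. By Moussong's theorem $\Sigma$ has a CAT(0) metric $d$, which we take to be $G$-invariant. The fixed set of a reflection is called a wall. It divides $\Sigma$ into two convex closed half-spaces. The vertex $x_0\in K$ given by the empty subset of $S$ is fixed by $\Omega$.

Choose a Euclidean space $V$ on which $\Omega$ acts properly, cocompactly and isometrically. We let $(X,D,T)$ be one of the following.

- In Section 5: $X=\Sigma$, $D=K$, and $T$ is the given triangulation of $K$.
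- In Section 6: $X=\Sigma\times V$, $D=K\times V$, and $T$ is an iterated barycentric subdivision of an $\Omega$-invariant product cell structure on $D$.

In both cases the vertices of the simplices are ordered in an $\Omega$-invariant way. The $W$-translates of $T$ triangulate $X$.

The $W$-stabilizer of $\tau\in T$ is $W_{J(\tau)}$ for a spherical set $J(\tau)$. Every simplex $\sigma$ of $X$ equals $w\tau$ for a unique $\tau\in T$, called its *type*. Let $w(\sigma)$ be the shortest such $w$, and let $b_\sigma$ be the barycentre of $\sigma$. We include the empty simplex $\emptyset$, of dimension $-1$, with $w(\emptyset)=e$.

Write $u\preceq w$ if $\ell(u)+\ell(u^{-1}w)=\ell(w)$. Equivalently, every wall that separates $D$ from $uD$ also separates $D$ from $wD$. Let $Y(\sigma)$ be the intersection of the closed half-spaces that contain both $D$ and $w(\sigma)D$. It is a convex subcomplex of $X$.

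By minimality of $w(\sigma')$, a wall separates $D$ from $w(\sigma')D$ precisely when the interior of $\sigma'$ lies strictly on the side opposite to $D$. Therefore
$$\sigma'\subset Y(\sigma)\iff w(\sigma')\preceq w(\sigma).$$
In particular $Y(\sigma')\subset Y(\sigma)$ for every face $\sigma'$ of $\sigma$.

Put
$$E_{-1}=\mathcal H,\qquad E_k=\bigoplus_{\tau\in T,\ \dim\tau=k}\mathcal H_W\otimes_{\mathcal H_{J(\tau)}}\mathcal H\quad(k\ge0).$$
The algebra $\mathcal H_W$ acts from the left and $\mathcal H$ from the right. We let $N_\omega$ act from the left by
$$(a\otimes b)_\tau\mapsto(N_\omega aN_\omega^{-1}\otimes N_\omega b)_{\omega\tau}.$$
This makes $E=\bigoplus_kE_k$ an $\mathcal H$-bimodule, and we denote the left action by $\pi$.

For a face $\tau'$ of $\tau$ we have $J(\tau)\subset J(\tau')$. This gives a natural surjection $\partial_{\tau'\tau}$ between the corresponding summands. The alternating sums of these maps, together with the multiplication $E_0\to\mathcal H$, form a differential $\partial$ of bimodules.

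As a right module $E$ is free, with basis $e_\sigma=(N_{w(\sigma)}\otimes1)_\tau$ and $e_\emptyset=1$. For $w=w(\sigma)$, Deodhar's lemma gives
$$\pi(N_s)e_\sigma=\begin{cases}e_{s\sigma}&\text{if }s\sigma\ne\sigma\text{ and }sw>w,\\ e_{s\sigma}+\eta_se_\sigma&\text{if }sw<w,\\ e_\sigma N_{w^{-1}sw}&\text{if }s\sigma=\sigma.\end{cases} \tag{4.1}$$
In the first two cases $w(s\sigma)=sw$. In the last case $w^{-1}sw\in S$ and $sw>w$.

Call a linear operator $k$ on the augmented simplicial chain complex of $X$ *triangular* if $k(\sigma)$ is supported in $Y(\sigma)$ for all $\sigma$. It then defines a right module map
$$\tilde k(e_\sigma)=\sum_{\sigma'}k_{\sigma'\sigma}\,e_{\sigma'}N_{w(\sigma')^{-1}w(\sigma)}. \tag{4.2}$$
The assignment $k\mapsto\tilde k$ is multiplicative, because lengths add along $\preceq$. It sends the simplicial boundary to $\partial$. Thus every triangular contraction of the chain complex gives a contraction of $(E,\partial)$. All this is valid over any commutative ring of coefficients.

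### 4.2. Contractions

We repeatedly use the following remark. If a reduced cycle is supported in a nonempty convex subset $Z$ of a subcomplex $Y$, then it bounds in the subcomplex generated by the simplices of $Y$ that meet $Z$.

For $X=\Sigma$ put $\rho(\sigma)=d(x_0,b_\sigma)$ and $\rho(\emptyset)=0$. Let $k_\infty$ send $\emptyset$ to $x_0$ and all other simplices to $0$.

**Lemma 4.1.** *Let $X=\Sigma$. There exist $M>0$ and triangular operators $k_n$ $(n\ge0)$ of degree $1$, with $k_n(\emptyset)=0$, such that:*

1. *$k_\infty+\sum_nk_n$ is a contraction of the augmented chain complex;*
2. *$\|k_n(\sigma)\|_{\ell^1}\le M$;*
3. *every $\sigma'$ that occurs in $k_n(\sigma)$ satisfies $d(b_\sigma,b_{\sigma'})\le n+M$ and $\rho(\sigma')\le\rho(\sigma)-n+M$.*

*Proof.* Up to the action of $W$ there are only finitely many subcomplexes of a given diameter. So the above remark has a uniform version. For every $R$ there is an $R'$ such that, for each convex subcomplex $Y$ and each $y\in Y$, a reduced cycle $z$ in $Y\cap B(y,R)$ bounds a chain in $Y\cap B(y,R')$ of norm at most $R'\|z\|_{\ell^1}$.

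Let $c_n$ move $x\in\Sigma$ towards $x_0$ over the distance $\min(n,d(x_0,x))$. Comparison with the Euclidean plane shows that $c_n$ is $1$-Lipschitz. By convexity $c_n(b_\sigma)\in Y(\sigma)$. Put $r(\sigma)=\max_{x\in\sigma}d(x_0,x)$. Let $f_\infty$ be the chain map that fixes $\emptyset$, sends all vertices to $x_0$ and kills the other simplices.

We construct chain maps $f_n$, with $f_0=\mathrm{id}$ and $f_n(\emptyset)=\emptyset$, and operators $k_n$ satisfying
$$\partial k_n+k_n\partial=f_n-f_{n+1}.$$
We require that $f_n(\sigma)$ and $k_n(\sigma)$ lie in $Y(\sigma)$ within bounded distance of $c_n(b_\sigma)$, and have bounded norm. The bounds may depend only on $\dim\sigma$.

We use induction on $\dim\sigma$. If $n\ge r(\sigma)$, put $f_n(\sigma)=f_\infty(\sigma)$ and $k_n(\sigma)=0$. This is consistent, since the faces of $\sigma$ satisfy the same inequality. Otherwise obtain $f_n(\sigma)$, for $n>0$, by filling the cycle $f_n(\partial\sigma)$. Then obtain $k_n(\sigma)$ by filling $f_n(\sigma)-f_{n+1}(\sigma)-k_n(\partial\sigma)$. By induction both cycles lie in $Y(\sigma)$ near $c_n(b_\sigma)$ and have bounded norm, so the uniform filling applies.

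Summing over $n$ gives 1, because $\partial k_\infty+k_\infty\partial=f_\infty$. Part 2 holds by construction. Part 3 holds because $k_n(\sigma)\neq0$ forces $n<r(\sigma)$, and $r(\sigma)-\rho(\sigma)$ is bounded. $\square$

**Lemma 4.2.** *Let $X=\Sigma\times V$ and $\nu=\dim X$, and suppose that the simplices of $T$ have diameter at most $\delta$. Fix $x\in D$ and put $b_\emptyset=x$. There is a triangular contraction $h^x$ such that $h^x(\sigma)$ is supported within distance $(2\nu+3)\delta$ of the geodesic $[x,b_\sigma]$.*

*Proof.* Let $h^x(\emptyset)$ be a vertex of $D$ within distance $\delta$ of $x$. We show by induction that the bound $(2k+3)\delta$ can be achieved in dimension $k$.

Let $\dim\sigma=k$. For a nonempty face $\sigma'$, the geodesic $[x,b_{\sigma'}]$ lies within $\delta$ of $[x,b_\sigma]$. So the cycle $\sigma-h^x(\partial\sigma)$ lies in the intersection of $Y(\sigma)$ with the closed $(2k+2)\delta$-neighbourhood of $[x,b_\sigma]$. This set is convex, and we fill the cycle by the above remark. $\square$

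## 5. Topological K-theory

For nearby $q,q'\in L$ we turn $E$ into a Kasparov $(C_q,C_{q'})$-module. The main step is to show that for $q=q'$ it induces the identity on $K$-theory. In this section $X=\Sigma$.

### 5.1. Hilbert modules

For a nonempty face $\tau'$ of $\tau\in T$, define a bounded function on $W$ by $\varphi_{\tau'\tau}(w)=\rho(w\tau')-\rho(w\tau)$. It is right $W_{J(\tau)}$-invariant.

**Lemma 5.1.** *For $s\in S$ we have $\varphi_{\tau'\tau}(sw)-\varphi_{\tau'\tau}(w)\to0$ as $\ell(w)\to\infty$.*

*Proof.* Put $x=b_{w\tau}$, $y=b_{w\tau'}$ and $x_1=sx_0$. For $i=0,1$ write
$$u_i=d(x_i,y)-d(x_i,x),\qquad v_i=d(x_i,y)+d(x_i,x).$$
We have to estimate $u_1-u_0$. The quadrilateral inequality in CAT(0) spaces [BeNi] says that
$$|u_0v_0-u_1v_1|\le2\,d(x_0,x_1)\,d(x,y).$$
Also $|u_1|\le d(x,y)$ and $|v_0-v_1|\le2d(x_0,x_1)$. Hence $|u_0-u_1|\,v_0\le4\,d(x_0,x_1)\,d(x,y)$. The right hand side is bounded, while $v_0\to\infty$. $\square$

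For $q,q'\in L$ and spherical $J$, consider on $\ell^2(W)\otimes C_{q'}$ the positive operator
$$a_J=\sum_{s\in J}\big(R_s^q\otimes1-1\otimes N_s\big)^2,$$
where $R_s^q$ is right multiplication by $N_s$ in $\mathcal H_W(q)$. It comes from the finite dimensional $C^*$-algebra $\mathcal H_J(q)^{op}\otimes\mathcal H_J(q')$. This algebra acts faithfully on $\ell^2(W_J)\otimes\ell^2(W_J)$, and there $a_J$ is a matrix depending continuously on $(q,q')$.

Let $q=q'$, and let $M$ be a Hilbert space or Hilbert module with a unital $*$-action of $\mathcal H_J$. In $\ell^2(W_J)\otimes M$, the orthogonal complement of $\ker a_J$ is the sum of the images of the operators $R_s^q\otimes1-1\otimes N_s$. This sum is the kernel of the action map $\mathcal H_J\otimes M\to M$. So the orthogonal projection induces a bijection
$$\mathcal H_J\otimes_{\mathcal H_J}M\xrightarrow{\ \sim\ }\ker a_J. \tag{5.1}$$
In particular the kernel of the above matrix has constant dimension along the diagonal $q=q'$.

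Fix $q_0\in L$. By the above, there are $c>0$ and a compact convex neighbourhood $U$ of $q_0$ with the following property. For all $J$ and all $q,q'\in U$ the number $c$ is not in the spectrum of $a_J$, and for $q=q'$ the only spectrum in $[0,c]$ is $0$.

Let $P_J$ be the spectral projection of $a_J$ for $[0,c)$. It depends continuously on $(q,q')\in U\times U$. We define a Hilbert $C_{q'}$-module, graded by $\dim\tau$:
$$\mathcal E(q,q')=\bigoplus_{\tau\in T}P_{J(\tau)}\big(\ell^2(W)\otimes C_{q'}\big).$$

Let $\mathcal H_W(q)$ act by left multiplication on $\ell^2(W)$, and let $N_\omega$ act by $(\delta_w\otimes b)_\tau\mapsto(\delta_{\omega w\omega^{-1}}\otimes N_\omega b)_{\omega\tau}$. This is an action of $\mathcal H(G,q)$ on $\bigoplus_\tau\ell^2(W)\otimes C_{q'}$, and it commutes with $\bigoplus_\tau P_{J(\tau)}$.

It extends to $C_q$. To see this, represent $C_{q'}$ on $\ell^2(G)$. For fixed $\tau\in T$ and $u\in W$, the vectors $(\delta_w\otimes N_\omega N_u)_{\omega\tau}$ span a copy of the regular representation of $\mathcal H(G,q)$, in which they correspond to $N_wN_\omega$. These copies exhaust the space. We denote the action of $C_q$ on $\mathcal E(q,q')$ again by $\pi$.

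For $t>0$ put
$$\partial_t=\sum_{\tau,\tau'}[\tau:\tau']\,P_{J(\tau')}\,e^{t\varphi_{\tau'\tau}}\,P_{J(\tau)},\qquad F_t=\partial_t+\partial_t^*,$$
where $[\tau:\tau']$ is the incidence number. The operator $\partial_t$ commutes with $\pi(N_\omega)$. By (2.2) and Lemma 5.1, the commutator of $N_s$ and $e^{t\varphi_{\tau'\tau}}$ is compact on $\ell^2(W)$. Hence $F_t$ commutes with $\pi(C_q)$ modulo compact operators.

Suppose that $q=q'$, and define
$$\Phi:\bigoplus_{k\ge0}E_k\to\mathcal E(q,q),\qquad(a\otimes b)_\tau\mapsto P_{J(\tau)}(a\otimes b)_\tau .$$
Decompose $\ell^2(W)$ along the cosets of $W_{J(\tau)}$. By (5.1), $\Phi$ extends to an invertible adjointable operator on the Hilbert $C_q$-module with orthonormal basis $\{e_\sigma:\sigma\neq\emptyset\}$. It intertwines the left actions. Since $P_{J'}P_J=P_{J'}$ for $J\subset J'$, it carries $e^{t\rho}\partial e^{-t\rho}$ to $\partial_t$.

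### 5.2. An index computation

Fix $q\in U$. From now on $\partial_t$ also denotes $e^{t\rho}\partial e^{-t\rho}$ on all of $E$, including the augmentation $E_0\to E_{-1}$. Here scalar functions of $\sigma$ act diagonally in the basis $\{e_\sigma\}$.

For $\xi=\sum e_\sigma\xi_\sigma\in E$ we define two norms:
$$\|\xi\|_{(1)}=\Big\|\sum_\sigma N_{w(\sigma)}|\xi_\sigma|\Big\|_o,\qquad\|\xi\|_{(2)}=\Big\|\sum_\sigma\xi_\sigma^*\xi_\sigma\Big\|_o^{1/2}.$$
The first is computed in $\mathcal H^+$. We regard right module endomorphisms of $E$ as matrices over $\mathcal H$. Such a matrix $Q$ is *dominated* by a nonnegative $b\in\mathcal H^+$ if
$$\sum_{\sigma'}N_{w(\sigma')}|Q_{\sigma'\sigma}|\le b\,N_{w(\sigma)}\quad\text{for all }\sigma .$$
In that case its operator norm for $\|\cdot\|_{(1)}$ is at most $\|b\|_o$. Domination is compatible with sums and products. From (4.1) and (4.2) we read off:

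- $\pi(N_g)$ is dominated by $N_g$;
- $\tilde k$ is dominated by the scalar $\sup_\sigma\|k(\sigma)\|_{\ell^1}$;
- a scalar function $f$ is dominated by $\sup|f|$.

For $i=1,2$ consider the matrices that are bounded for $\|\cdot\|_{(i)}$ and have finitely many nonzero entries in each row and column. Let $\mathcal L_i$ be the completion of this algebra in the operator norm. Define $\mathcal L_{12}$ in the same way, using the maximum of the two operator norms. In each case the closure of the finite matrices is an ideal, denoted $\mathcal K_1$, $\mathcal K_2$ or $\mathcal K_{12}$. A scalar function that vanishes at infinity lies in all three ideals.

The algebra $\mathcal L_2$ consists of adjointable operators, and $\mathcal K_2$ is the algebra of compact operators. Since $N_{w^{-1}}N_w\ge1$ in $\mathcal H^+$, the closure in $\mathcal K_1$ or $\mathcal K_{12}$ of the matrices supported on $n$ given simplices is $M_n(\mathcal A_0)$. By continuity of $K$-theory,
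$$K_0(\mathcal K_{12})\xrightarrow{\ \sim\ }K_0(\mathcal K_1)\cong K_0(\mathcal A_0), \tag{5.2}$$
and $K_0(\mathcal K_{12})\to K_0(\mathcal K_2)=K_0(C_q)$ is the map induced by $\mathcal A_0\to C_q$.

Put $\pi_u(a)=e^{u\rho}\pi(a)e^{-u\rho}$ and $\kappa=1+\max_sd(x_0,sx_0)$.

**Lemma 5.2.**

1. *For $t>0$ we have $\partial_t\in\mathcal L_1$, and there is an $h_t\in\mathcal L_1$ of degree $1$ with $\partial_th_t+h_t\partial_t=1$. Both depend continuously on $t$. The augmentation lies in $\mathcal K_1$.*
2. *There is a $t_0>0$, independent of $q\in U$, such that $\partial_{t_0},h_{t_0}\in\mathcal L_{12}$ and the augmentation of $\partial_{t_0}$ lies in $\mathcal K_{12}$.*
3. *For $0\le u\le\epsilon/\kappa$, the map $\pi_u$ extends to a homomorphism $\mathcal A_\epsilon\to\mathcal L_1$, and $\pi_u(a)$ is continuous in $u$. Moreover $\pi$ extends to a homomorphism $\mathcal A_0\to\mathcal L_{12}$.*
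4. *For such $a$ and $u$ and all $t>0$ we have $[\pi_u(a),\partial_t]\in\mathcal K_1$ and $[\pi(a),\partial_{t_0}]\in\mathcal K_{12}$. Also $[\pi_u(a),\partial_u]=0$ if $u>0$.*

*Proof.* 1. Apart from the augmentation, $\partial_t$ is the finite sum $\sum[\tau:\tau']\,\partial_{\tau'\tau}e^{t\varphi_{\tau'\tau}}$. The augmentation is a map dominated by $1$, composed with the function $e^{-t\rho}$, which vanishes at infinity. With the operators of Lemma 4.1 put
$$h_t=\tilde k_\infty+\sum_{n\ge0}e^{t\rho}\,\tilde k_n\,e^{-t\rho}.$$
The $n$-th term has finite rows and columns, and it is dominated by $Me^{t(M-n)}$. So the series converges in $\mathcal L_1$, locally uniformly in $t$.

2. The group $W$ is quasi-isometric to $\Sigma$, and $\|N_s\|_o$ is bounded on $U$. Hence there is a constant $C$, independent of $q\in U$, with the following property. Every row and column of $\tilde k_n$ has at most $e^{C(n+1)}$ nonzero entries, each of norm at most $e^{C(n+1)}$. By the Schur test, the $n$-th term of $h_t$ has norm at most $e^{2C(n+1)+t(M-n)}$ for $\|\cdot\|_{(2)}$. This is summable for $t>2C$.

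Similarly $\sum_\sigma e^{-t\rho(\sigma)}\|N_{w(\sigma)}\|_o$ converges for large $t$, which takes care of the augmentation. The maps $\partial_{\tau'\tau}$ are bounded by the Schur test.

3. We have $|\rho(s\sigma)-\rho(\sigma)|\le\kappa$, and $\rho$ is $\Omega$-invariant. So $\pi_u(N_g)$ is dominated by $e^{u\kappa\ell(g)}N_g$. This gives the extension to $\mathcal A_\epsilon$, with a uniform bound. Continuity in $u$ is clear on the generators and follows in general by density. Boundedness of $\pi$ for $\|\cdot\|_{(2)}$ follows by conjugation with $\Phi$.

4. The last claim holds because $\partial$ is a bimodule map. For the other claims we may ignore the augmentation, and it suffices to take $a=N_s$.

Let $Z$ be the off-diagonal part of the matrix (4.1). It is dominated by $N_s$ and is a partial isometry for $\|\cdot\|_{(2)}$. The operator $\pi(N_s)$ commutes with $\partial_{\tau'\tau}$, and its diagonal part commutes with scalar functions. Writing $f=e^{(t-u)\varphi_{\tau'\tau}}$, we obtain
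$$\big[\pi_u(N_s),\,\partial_{\tau'\tau}e^{t\varphi_{\tau'\tau}}\big]=\big(e^{u\rho}\,\partial_{\tau'\tau}Z\,e^{-u\rho}\big)\,(f-f\circ s).$$
The first factor is bounded for both norms. The second vanishes at infinity by Lemma 5.1. $\square$

Let $(\mathcal L,\mathcal K)$ be one of the above pairs, and let $p\in M_m(\mathcal L)$ be an idempotent of degree $0$. Suppose that $\partial'$ and $h$ have degrees $-1$ and $1$, and that modulo $\mathcal K$
$$\partial'^2=0,\qquad[p,\partial']=0,\qquad\partial'h+h\partial'=1 .$$
Modulo $\mathcal K$ the square of $p(\partial'+h)p$ equals $p+(php)^2$, and $php$ is nilpotent. So $p(\partial'+h)p$ is an isomorphism modulo $\mathcal K$ from the even part of $p$ to the odd part. It has an index
$$\operatorname{ind}(p,\partial')\in K_0(\mathcal K).$$
The index does not depend on $h$, since the possible $h$ form a convex set. It is natural in $(\mathcal L,\mathcal K)$ and invariant under homotopies of $(p,\partial',h)$. It vanishes if the three relations hold exactly.

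**Proposition 5.3.** *The operator $F_{t_0}$ on $\mathcal E(q,q)$ is invertible modulo compact operators. The resulting class $\gamma(q,q)\in KK(C_q,C_q)$ acts as the identity on $K_*(C_q)$.*

*Proof.* Write $\partial'=\partial_{t_0}$ on $\mathcal E(q,q)$. By Lemma 5.2.2 it has a contraction $h$ modulo compact operators. In any representation of the Calkin algebra, $\partial'h+h\partial'=1$ implies
$$\|\xi\|\le\|h\|\big(\|\partial'\xi\|+\|\partial'^*\xi\|\big).$$
So $\Delta=F_{t_0}^2=\partial'\partial'^*+\partial'^*\partial'$ is invertible in the Calkin algebra. Thus a normalization of $F_{t_0}$ defines a Kasparov module.

Let $p\in M_m(\mathcal A_\epsilon)$ be an idempotent, and take $0<t\le\epsilon/\kappa$. By Lemma 5.2 and homotopy invariance, in $K_0(\mathcal K_1)$ we have
$$0=\operatorname{ind}(\pi_t(p),\partial_t)=\operatorname{ind}(\pi(p),\partial_t)=\operatorname{ind}(\pi(p),\partial_{t_0}).$$
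The last index is also defined in $K_0(\mathcal K_{12})$, and by (5.2) it vanishes there. Hence it vanishes in $K_0(\mathcal K_2)=K_0(C_q)$.

We compute this last index in another way. The augmentation is compact, so $E_{-1}$ contributes $-[p]$. For the remaining part we pass to $\mathcal E(q,q)$ via $\Phi$, and we use the contraction $\partial'^*\Delta^{-1}$ in the Calkin algebra. There the operators $\partial'+\partial'^*\Delta^{-r}$, for $0\le r\le1$, are invertible and commute with $\pi(p)$. So this part contributes the index of $\pi(p)F_{t_0}\pi(p)$, which is $\gamma(q,q)[p]$.

Thus $\gamma(q,q)[p]=[p]$, and Lemma 3.3 proves the claim for $K_0$.

Now replace $\Omega$ by $\Omega\times\mathbb Z$, with $\mathbb Z$ acting trivially. This replaces $C_q$ by $C_q\otimes C(S^1)$ and $\gamma(q,q)$ by $\gamma(q,q)\otimes1$. Since $K_1(C_q)$ is a natural direct summand of $K_0(C_q\otimes C(S^1))$, the claim for $K_1$ follows. $\square$

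### 5.3. Changing the labels

The next result is the precise form of Theorem 1.1.

**Theorem 5.4.** *There is a unique family of isomorphisms $I_{q,q'}:K_*(C_q)\to K_*(C_{q'})$, for $q,q'\in L$, such that:*

1. *$I_{q',q''}I_{q,q'}=I_{q,q''}$;*
2. *if $\alpha:[0,1]\to L$ is a path and $x\in K_*(C_\alpha)$, then $I_{\alpha(0),\alpha(1)}$ sends the fibre of $x$ at $0$ to its fibre at $1$.*

*Proof.* Let $\beta:U\times U\to L$ be the second projection. Consider the $C^*$-algebra of norm-continuous operator-valued functions on $U\times U$ generated by $C(U\times U,B(\ell^2(T\times W)))\otimes1$ and $1\otimes C_\beta$. It contains the ideal $\mathbb K(\ell^2(T\times W))\otimes C_\beta$. It also contains the self-adjoint element
$$F_{t_0}+1-\bigoplus_\tau P_{J(\tau)}.$$

By Proposition 5.3 and spectral permanence, this element is invertible modulo the ideal in the fibre at $(q_0,q_0)$. Lift an inverse and the compact error terms to sections. By norm continuity the lift is an approximate inverse near $(q_0,q_0)$. After shrinking $U$, we may therefore assume that $F_{t_0}$ is invertible modulo compact operators over all of $U\times U$.

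By pullback, any two paths $\alpha,\alpha'$ in $U$ give a class $\gamma(\alpha,\alpha')\in KK(C_\alpha,C_{\alpha'})$. It is compatible with evaluation at points of $[0,1]$. We draw two consequences.

(a) Let $y\in K_*(C_{\alpha(0)})$. Apply $\gamma(\alpha(0),\alpha)$, with a constant first path, to $y\otimes1$. We get a class in $K_*(C_\alpha)$ whose fibre at $z$ is $\gamma(\alpha(0),\alpha(z))y$. By Proposition 5.3 its fibre at $0$ is $y$.

(b) Let $x\in K_*(C_\alpha)$, with fibres $x_z$, and let $q''\in U$. Then $\gamma(\alpha,q'')x$ lies in $K_*(C[0,1]\otimes C_{q''})$. So $\gamma(\alpha(z),q'')x_z$ does not depend on $z$. Taking $q''=\alpha(1)$ and using Proposition 5.3, we get $\gamma(\alpha(0),\alpha(1))x_0=x_1$.

Apply (b) to the class from (a). This shows that, as maps on $K$-theory,
$$\gamma(q',q'')\,\gamma(q,q')=\gamma(q,q'')\qquad(q,q',q''\in U).$$
Since $\gamma(q,q)$ is the identity, all these maps are isomorphisms. By (b) they satisfy 2 for paths in $U$, and by (a) they are the only maps that do.

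The point $q_0$ was arbitrary, and by this uniqueness the maps agree on overlapping neighbourhoods. So the groups $K_*(C_q)$ form a local system on $L$. As $L$ is simply connected, the theorem follows. $\square$

## 6. Periodic cyclic homology

We connect $\mathcal H(G,q)$ to $\mathbb C[G]$ by a family over an affine curve. We will show that the periodic cyclic homology of this family is a union of vector bundles with connection. In this section $X=\Sigma\times V$ and $\nu=\dim X$.

Let $q$ be as in Theorem 1.2, and consider the Hecke algebra over $\mathbb C[z]$ with $z\eta_s$ in place of $\eta_s$. Let $f\in\mathbb C[z]$ be the product of the discriminants of the regular trace forms of the algebras $\mathcal H_J$, for $J$ spherical. By semisimplicity $f(0)f(1)\ne0$.

We work over the principal ideal domain $R=\mathbb C[z,1/f]$. From now on $\mathcal H$ is the Hecke algebra over $R$, and tensor products and homology are taken over $R$. Every $\mathcal H_J$ is a separable $R$-algebra, since its regular trace form is nondegenerate.

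Let $\mathcal C$ be the $R$-linear category whose objects are the points of $D$, with $\mathcal C(x,y)=\mathcal H$. Composition is the multiplication $\mathcal C(x,y)\otimes\mathcal C(y,y')\to\mathcal C(x,y')$. All objects are isomorphic, so $\mathcal C$ has the same Hochschild and cyclic homology as $\mathcal H$.

We give $N_g\in\mathcal C(x,y)$ the *level* $d(x,gy)$. The level of a tensor of basis elements is the sum of their levels. The level of a linear combination is the maximum over its terms.

**Lemma 6.1.** *Composition in $\mathcal C$ does not increase the level.*

*Proof.* We first show that
$$d(x,uy)\le d(x,wy)\qquad\text{if }x,y\in D\text{ and }u\le w\text{ in the Bruhat order}.$$
It suffices to consider $u=rw<w$ with $r$ a reflection. The wall of $r$ separates $D$ from $wD$, so it meets $[x,wy]$ in a point $m$. Then $d(x,rwy)\le d(x,m)+d(m,wy)=d(x,wy)$.

By (2.1), every term of $N_gN_h$ is a multiple of some $N_{gh_I}$. Since $\Omega$ preserves $D$, the above inequality gives
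$$d(x,gh_Iy')\le d(x,gy)+d(y,h_Iy')\le d(x,gy)+d(y,hy').\qquad\square$$

Hence the chains of level $<r$ form a cyclic submodule $M_r$ of the Hochschild complex of $\mathcal C$.

**Lemma 6.2.** *Let $0<r<r'$.*

1. *$HH_m(M_r)=0$ for $m>\nu$.*
2. *For every $m$, the maps $HH_m(M_r)\to HH_m(M_{r'})$ and $HC_m(M_r)\to HC_m(M_{r'})$ have finitely generated images.*

*Proof.* Take a triangulation $T$ of mesh at most $\delta$. We regard $E_k$ as a $\mathcal C$-bimodule, with $E_k(x,y)=E_k$ and $E_{-1}=\mathcal C$. For $\sigma$ of type $\tau$ and dimension $k\ge0$, we give $e_\sigma N_g\in E_k(x,y)$ the level
$$d(x,b_\sigma)+d(b_\tau,gy)+2k\delta .$$

*Step 1: the bimodules $E_k$.* Let $A_\tau$ be the span of the $N_g$ with $gb_\tau=b_\tau$. It is the crossed product of $\mathcal H_{J(\tau)}$ with a finite group, so it is separable. Its elements have level $0$ in $\mathcal C(b_\tau,b_\tau)$. For $k\ge0$,
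$$E_k\cong\bigoplus_\tau\mathcal H\otimes_{A_\tau}\mathcal H,$$
where $\tau$ runs over representatives of the finitely many $\Omega$-orbits of $k$-simplices of $T$.

The tensor $N_g\otimes N_{g'}$ maps to a combination of elements $e_{g\tau}N_{g''}$ of level $d(x,gb_\tau)+d(b_\tau,g'y)+2k\delta$. Every basis element is the image of such a tensor of the same level. So the filtration on $\mathcal H\otimes_{A_\tau}\mathcal H$ is the quotient filtration from $\mathcal C(x,b_\tau)\otimes\mathcal C(b_\tau,y)$, shifted by $2k\delta$. A separability idempotent of $A_\tau$ splits the quotient map without increasing levels.

The Hochschild complex of $\mathcal C$ with coefficients in $\mathcal C(-,b_\tau)\otimes\mathcal C(b_\tau,-)$ is the bar resolution of $\mathcal C(b_\tau,b_\tau)$. Its standard contraction inserts the identity of $b_\tau$, and this preserves levels. Since $G$ acts properly on $X$, only finitely many $N_g\in\mathcal C(b_\tau,b_\tau)$ have level below a given bound.

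It follows that, for $k\ge0$, the part of level $<r'$ of the Hochschild complex $C_*(\mathcal C,E_k)$ has homology only in degree $0$, and that this homology is finitely generated.

*Step 2: the differential and the contraction.* Consider a term $e_\sigma b\mapsto e_{\sigma'}N_ub$ of an operator (4.2) on $E(x,y)$. Let $\tau,\tau'$ be the types of $\sigma,\sigma'$, and use $x$ as the barycentre of the empty simplex. Then $N_u\in\mathcal C(b_{\tau'},b_\tau)$ has level $d(b_{\sigma'},b_\sigma)$. By Lemma 6.1 this term raises the level by at most
$$d(x,b_{\sigma'})+d(b_{\sigma'},b_\sigma)-d(x,b_\sigma),$$
plus the change in the shift $2k\delta$. So $\partial$ does not raise the level. The contraction $\tilde h^x$ from Lemma 4.2 raises it by at most $C\delta$, where $C=4\nu+8$.

Let $\mathcal T_{r'}$ be the part of level $<r'$ of the total complex of the $C_n(\mathcal C,E_k)$ with $k\ge0$. By Step 1, $H_m(\mathcal T_{r'})$ is finitely generated, and it vanishes for $m>\nu$.

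*Step 3: lifting cycles.* Let $c$ be an $m$-cycle of $M_r$. We regard it as a cycle in the augmented total complex, which includes $k=-1$.

The component of a total cycle with the largest $n$ is a $\partial$-cycle. Apply $\tilde h^x$ to its $E$-factor and subtract the total boundary of the result, with the appropriate sign. This lowers the largest $n$. After $m+1$ such steps we have written $c$ as the boundary of a chain of level $<r+(m+1)C\delta$.

Choose $\delta$ with $(m+1)C\delta<r'-r$. Then $c$ is homologous in $M_{r'}$ to the image of a cycle of $\mathcal T_{r'}$. So the image of $HH_m(M_r)\to HH_m(M_{r'})$ is finitely generated, and it is zero for $m>\nu$. Since $M_r=\bigcup_{r''<r}M_{r''}$, this proves 1 and the first half of 2.

*Step 4: cyclic homology.* Let $A_r\to B_r\to A'_r$ be a directed system of exact sequences of $R$-modules. Suppose that the transition maps of $A$ and $A'$ have finitely generated images. For $r<r''<r'$, the image of $B_r$ in $B_{r'}$ is then generated by finitely many elements together with a submodule of the image of $A_{r''}$. So it is finitely generated.

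Apply this to $HH_m\to HC_m\to HC_{m-2}$ and use induction on $m$. $\square$

*Proof of Theorem 1.2.* By Lemma 6.2.1 and Connes' exact sequence, $HP_m(M_r)=HC_m(M_r)$ for $m\ge\nu$. The same holds for $\mathcal H$, because Hochschild and cyclic homology commute with increasing unions. Hence
$$HP_*(\mathcal H)=\varinjlim_rHP_*(M_r).$$
By Lemma 6.2.2 the image $\mathcal V_r$ of $HP_*(M_r)$ in $HP_*(\mathcal H)$ is finitely generated over $R$.

The normalized periodic complex of $\mathcal C$ carries Getzler's Gauss–Manin connection ([Get]; see [She] for categories). This is an operator $\nabla=d/dz+\Theta$ that commutes with $b+B$. The derivative is taken in the basis of tensors of the $N_g$. The operator $\Theta$ is $R$-linear, and it is a universal combination of compositions of the following operations:

- multiplying two adjacent entries;
- applying the $z$-derivative of the multiplication to two adjacent entries;
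- permuting the entries cyclically;
- inserting an identity morphism.

By Lemma 6.1 none of these raises the level. So $\nabla$ preserves the periodic complex of each $M_r$, and hence each $\mathcal V_r$.

A finitely generated module with a connection on a smooth complex curve is locally free. Thus $HP_*(\mathcal H)$ is an increasing union of vector bundles with compatible connections. In particular it is torsion free.

For $z\in\mathbb C$ with $f(z)\ne0$, let $\mathcal H_z$ be the specialized algebra and $\mathbb C_z$ the residue field. The cyclic complex of $\mathcal H$ consists of free $R$-modules. The universal coefficient theorem gives $HH_m(\mathcal H_z)=0$ for $m>\nu+1$. For $m>\nu$ it then gives
$$HP_m(\mathcal H_z)=HC_m(\mathcal H_z)=HC_m(\mathcal H)\otimes_R\mathbb C_z .$$
Therefore $HP_*(\mathcal H_z)=\varinjlim_r\mathcal V_r\otimes_R\mathbb C_z$.

Choose a path from $0$ to $1$ in $\{z:f(z)\ne0\}$. Parallel transport in the bundles $\mathcal V_r$ is compatible with the inclusions. In the limit it gives $HP_*(\mathbb C[G])\cong HP_*(\mathcal H(G,q))$. $\square$

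For positive $q$ the algebras $\mathcal H_J$ are $C^*$-algebras for all real $z$. So Theorem 1.2 applies, and the path $[0,1]$ makes the isomorphism canonical.

*Proof of Corollary 1.3.* By Theorems 1.1 and 1.2 and Corollary 3.2, we may assume that $q=1$.

The group $G$ has the Haagerup property [BJS], so it satisfies the Baum–Connes conjecture [HK]. The CAT(0) space $X$ is a cocompact classifying space for proper $G$-actions. Thus $K_*(C_r^*(G))\cong K_*^G(X)$. The equivariant Chern character [Lü] identifies $K_i^G(X)\otimes\mathbb C$ with the sum in the corollary.

By Burghelea's theorem [Bur],
$$HC_m(\mathbb C[G])\cong\bigoplus_{\langle g\rangle\text{ finite order}}\ \bigoplus_{n\ge0}H_{m-2n}(Z_G(g);\mathbb C)\ \oplus\bigoplus_{\langle g\rangle\text{ infinite order}}H_m(Z_G(g)/g^{\mathbb Z};\mathbb C).$$
The homology of each $Z_G(g)$ vanishes in degrees above $\nu$, since this group acts properly on $X$.

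If $g$ has infinite order, translation along its axes defines a homomorphism $Z_G(g)\to\mathbb R$ that is nonzero on $g$ [BH, II.6.8]. So the central extension $g^{\mathbb Z}\to Z_G(g)\to Z_G(g)/g^{\mathbb Z}$ has zero Euler class over $\mathbb C$. By the Gysin sequence, $H_m(Z_G(g)/g^{\mathbb Z};\mathbb C)$ is a quotient of $H_m(Z_G(g);\mathbb C)$.

Hence the classes of infinite order do not contribute for $m>\nu$. In that range $HC_m=HP_m$, which completes the proof. $\square$

## 7. Examples and calculations

The above results reduce the $K$-theory of $C_r^*(G,q)$ to the equivariant $K$-homology of a finite $G$-CW complex. In particular the $K$-groups are always finitely generated. We compute them for one family, and we show that Theorem 1.2 needs a hypothesis on $q$.

**Triangle groups.** Let $G=W$ have three generators, with pairwise products of odd orders $m_1,m_2,m_3\ge3$. Unless all $m_i$ equal $3$, this is a cocompact reflection group of the hyperbolic plane. In that case it is neither affine nor right-angled. All reflections are conjugate, so there is a single label $q$.

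The fundamental triangle gives the complex of representation rings
$$0\to\mathbb Z\to\bigoplus_{i=1}^3R(\mathbb Z/2\mathbb Z)\to\bigoplus_{i=1}^3R(D_{m_i})\to0,$$
where $D_m$ is the dihedral group of order $2m$. For odd $m$ the two reflection subgroups of $D_m$ are conjugate. Induction embeds $R(\mathbb Z/2\mathbb Z)=\mathbb Z^2$ in $R(D_m)$ as a direct summand, with a complement of rank $(m-1)/2$.

So the homology in degree $0$ is free of rank $2+\sum_i(m_i-1)/2$. In degree $1$ it is $\mathbb Z^2/\mathbb Z(1,1)$, and in degree $2$ it vanishes. The equivariant Atiyah–Hirzebruch spectral sequence collapses, and Theorem 1.1 gives for every $q>0$
$$K_0(C_r^*(W,q))\cong\mathbb Z^{(m_1+m_2+m_3+1)/2},\qquad K_1(C_r^*(W,q))\cong\mathbb Z .$$
For $m_1=m_2=m_3=3$ we recover the groups $\mathbb Z^5$ and $\mathbb Z$ found in [So1, Section 6.3].

For $q\in\mathbb C^\times$, the Hecke algebra of $D_m$ is semisimple if and only if $(1+q)(1+q+\dots+q^{m-1})\neq0$ [GU]. By Theorem 1.2, the complexifications of the above groups compute $HP_*(\mathcal H(W,q))$ whenever $q$ is neither $-1$ nor a nontrivial $m_i$-th root of unity.

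**A non-semisimple label.** For $W=\mathbb Z/2\mathbb Z$ and $q=-1$ we have $\mathcal H(W,q)\cong\mathbb C[x]/(x^2)$. Its $HP_0$ has dimension one, whereas $HP_0(\mathbb C[W])$ has dimension two. So the semisimplicity hypothesis cannot be omitted from Theorem 1.2.
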